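\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}

\title{Sparse Markov Decision Processes Can Be Solved\\ in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves a Markov decision process with $m$ state-action pairs, input size $N$ and discount factor $\gamma$ to accuracy $\eps$ in time $\Ot\big(Nm^{2/3}\log^2\frac{1}{(1-\gamma)\eps}\big)$. For a sparse process on $n$ states, with $1/(1-\gamma)$ and $1/\eps$ polynomially bounded, this is $\Ot(n^{5/3})$. To our knowledge, all earlier bounds with polylogarithmic dependence on $1/(1-\gamma)$ come from general linear program solvers and are at least quadratic.

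Ding, Kyng and Zhang proved that 2-commodity flow is as hard as general linear programming. Our result is evidence that Markov decision processes are not: they can be solved faster than anyone knows how to solve even one general sparse system of linear equations.

The algorithm never solves the Newton systems of an interior point method. We show that the constraint space of a Markov decision process has an oblique projection that can be applied by one directed Laplacian solve and whose factorization norm is $O(\log m)$. This reduces the problem to logarithmically many matrix games. We solve each game in $\Ot(m^{2/3})$ steps of nearly-linear cost, by maintaining an implicit low-rank preconditioner.
\end{abstract}

\section{Introduction}

A Markov decision process (MDP) is a Markov chain in which a controller chooses, at every state, one of several transition distributions. The goal is to minimize the expected total cost. MDPs are the basic model of planning under uncertainty, and they form one of the oldest families of structured linear programs~\cite{Put94}. We show that this structure can be used to solve them to high accuracy in subquadratic time, even when the discount factor is very close to one. Throughout, $n$ is the number of states, $m$ is the number of state-action pairs, $N$ is the input size, and $H$ is the horizon, which is $1/(1-\gamma)$ for discount factor $\gamma$.

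\paragraph{Easy and hard structure.}
Some structure in a linear program (LP) is known to help. Laplacian solvers gave an $\Ot(N^{3/2})$ algorithm for minimum cost flow~\cite{DS08}, and that problem is now solved in almost-linear time~\cite{CKL+22}. Other structure provably does not help. Ding, Kyng and Zhang~\cite{DKZ22} reduce every polynomially bounded LP to 2-commodity flow in nearly-linear time. Related reductions are known for structured linear equations~\cite{KZ20} and for packing LPs~\cite{KWZ20}.

\paragraph{Solving general linear programs.}
An LP with $m$ variables and constraints can be solved to high accuracy in time $m^{\omega+o(1)}$~\cite{CLS21,JKZ26}, where $\omega\ge 2$ is the exponent of matrix multiplication. A recent preprint gives $\omega\le 9/4$~\cite{Ope26}. Even for a polynomially conditioned system of $n$ linear equations with $O(n)$ nonzeros, the best known running time is $\Ot(n^2)$~\cite{Kel26}.

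\paragraph{Solving Markov decision processes.}
Algorithms designed for MDPs depend polynomially on the horizon. Value iteration takes time $\Ot(NH)$, and variance reduction gives $\Ot(N+mH^2)$~\cite{SWWY18,JKSW24}. Policy iteration needs a number of iterations polynomial in $m$ and $H$~\cite{Ye11}, and exponentially many when the horizon is unrestricted~\cite{Fea10}. Polylogarithmic dependence on $H$ has been obtained from general LP solvers. These give the bounds $\Ot(\sqrt n(N+n^2))$~\cite{LS15}, $\Ot(mn+n^{2.5})$~\cite{BLL+21} and $m^{\omega+o(1)}$.

\paragraph{On which side are Markov decision processes?}
A \emph{fixed} policy can be evaluated in nearly-linear time by directed Laplacian solvers~\cite{CKP+16,CKK+18}. This does not carry over directly to optimization. The Newton systems of an interior point method combine all actions of a state, and they are not Laplacian systems, directed or undirected. The same obstacle arises for 2-commodity flow, where it reflects real hardness~\cite{KZ20,DKZ22}. We show that for MDPs it can be avoided.

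\subsection{Background: The model of computation}

Like \cite{DKZ22,CLS21}, we work in the real RAM model. Arithmetic operations, comparisons, square roots and exponentials have unit cost, and we do not analyze bit complexity. Our algorithm does not use fast matrix multiplication. We make no assumption on the mixing time, the transition graph or the smallest transition probability.

\subsection{Previous work}

Our outer loop makes logarithmically many long steps, each based on one fixed projection. Jiang, Kyng and Z\"ocklein~\cite{JKZ26} use this outline for general LPs, with an orthogonal projection. It rests on the classical $\ell_1$ stability of the central path; see, e.g.,~\cite{VY96}.

Karmarkar, O'Carroll and Sidford~\cite{KOS25,KOS26} showed that matrix games can be solved with $\Ot(\eps^{-2/3})$ matrix-vector products, improving on $\Ot(\eps^{-1})$~\cite{Nem04}. Our inner loop follows their plan of taking long proximal steps while reusing a low-rank model of the locally rescaled matrix. A bound on products alone does not suffice for us. We have $\eps\approx 1/m$, and applying an explicitly stored model of rank even $m^{1/3}$ in each of $m^{2/3}$ steps would take quadratic time.

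Our individual steps are an entropic version of the Newton proximal extragradient method~\cite{MS12}. Sketched preconditioners are applied implicitly in~\cite{DMY25}, and dyadic update schedules are standard in inverse maintenance. Stopping random walks at random terminals is an idea from dynamic vertex sparsification~\cite{DGGP19}. The entrywise bound in Lemma~\ref{lem:walk} is a form of the known insensitivity of Markov chains to relative perturbations~\cite{OC93}.

\subsection{Our contributions}

The following statement is made precise in Theorem~\ref{thm:main}.

\begin{theorem}[Main Theorem (Informal)]
An $\eps$-optimal policy and $\eps$-accurate values of an MDP can be computed in expected time $\Ot(Nm^{2/3}\log^2(H/\eps))$. In particular, sparse MDPs with polynomially bounded horizon can be solved to inverse-polynomial accuracy in time $\Ot(n^{5/3})$.
\end{theorem}

The proof has two new ingredients. The first is structural. A randomized policy defines a projection onto the suitably scaled constraint space of the MDP. Its spectral norm can be of order $m$. We prove that its factorization norm is nevertheless $O(\log m)$ (Lemma~\ref{lem:gamma}).

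The second is a solver for matrix games of bounded factorization norm (Theorem~\ref{thm:game}). At the accuracy we need, its entire running time is that of $\Ot(\eps^{-2/3})$ matrix-vector products.

\paragraph{Open problems.}
We do not know whether MDPs can be solved in time $\Ot(N\sqrt m)$, or in almost-linear time. When states have many actions, one would like to replace $m^{2/3}$ by $n^{2/3}$. A fixed-precision analysis of the algorithm also remains to be done.

\subsection{Organization of the remaining paper}

Section~\ref{sec:prelim} defines the problems in our chain of reductions. Section~\ref{sec:results} states the results and outlines the argument. Section~\ref{sec:details} proves each reduction, and Section~\ref{sec:main} combines them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Products, quotients, inequalities and scalar functions of vectors are entrywise, and $\one$ is the all-ones vector. For matrices, $\norm{\cdot}$, $\norm{\cdot}_F$ and $\norm{\cdot}_*$ are the spectral, Frobenius and nuclear norms. The notation $\Ot$ hides powers of $\log N$, or of $\log(d/\eps)$ for a game of dimension $d$ and accuracy $\eps$. ``With high probability'' refers to the same parameters.

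We define the \emph{factorization norm} by
\[
\gamma_2(B)=\max_{\norm f_2,\norm q_2\le 1}\norm{\diag(f)\,B\diag(q)}_* .
\]
This agrees with the usual definition~\cite{LSS08}, but we use only the displayed formula. It gives a norm that is invariant under transposition and zero padding. This norm is at least the largest absolute entry and at most the sum of the absolute entries. Moreover, $\gamma_2(I)=1$ and $\gamma_2(uv^\top)=\norm u_\infty\norm v_\infty$.

\subsection{Problem Definitions}

\subsubsection{Markov Decision Processes}

\begin{definition}[\textsc{mdp}]
An MDP has $n$ states and $m$ actions. Each action $a$ belongs to one state $s(a)$, and every state has an action. We write $a\in s$ if $s(a)=s$. Action $a$ has a cost $c_a\in[-1,1]$ and a vector $p_a\in\R^n_{\ge0}$ with $\norm{p_a}_1\le1$. It moves the process to state $t$ with probability $p_a(t)$, and ends the process with the remaining probability.

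We are given $H\ge1$ such that under every stationary, possibly randomized, policy and from every state, the expected number of actions taken is at most $H$. The size $N$ is $m$ plus the number of nonzero $p_a(t)$.

Let $v^\pi$ be the vector of expected total costs of a policy $\pi$, and let $v^*$ be its entrywise minimum over deterministic policies. Given $\eps\in(0,1/2)$, the \textsc{mdp} problem asks for $y\in\R^n$ and a deterministic policy $\pi$ with
\[
y\le v^*\le v^\pi\le y+\eps\one .
\]
\end{definition}

A discounted MDP is the case $\norm{p_a}_1=\gamma$ for all $a$, with $H=1/(1-\gamma)$.

Let $E,P\in\R^{m\times n}$ have rows $e_{s(a)}^\top$ and $p_a^\top$, and put $A=E-P$. For $b>0$ we consider the dual pair of LPs
\[
\min\{c^\top x: A^\top x=b,\ x\ge0\},\qquad \max\{b^\top y: Ay\le c\}.
\]
We write $\sigma=c-Ay$ for the slacks and $x_s=\sum_{a\in s}x_a$. We use three standard facts.
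\begin{enumerate}
\item[(F1)] For a deterministic policy $\pi$, we have $v^\pi-y=(I-P_\pi)^{-1}\sigma_\pi$, where the subscript selects the actions of $\pi$. The inverse is nonnegative and has row sums at most $H$. In particular, $\sigma\ge0$ implies $y\le v^*$.
\item[(F2)] If $x>0$ and $b=A^\top x\ge0$, then $\norm x_1\le H\norm b_1$. Indeed, $x$ counts the expected uses of each action by the policy $x_a/x_{s(a)}$ started from the measure $b$.
\item[(F3)] If both LPs have strictly feasible points, then for every $\nu>0$ there is a feasible pair with $x_a\sigma_a=\nu$ for all $a$~\cite{Wri97}.
\end{enumerate}

\begin{definition}[\textsc{recenter}]
Let $c\in\R^m$ be any cost vector. A triple $(x,y,\mu)$ with $x>0$ and $\mu>0$ is \emph{centered} if
\[
\tfrac12\one\le A^\top x\le2\cdot\one,\qquad x\sigma\ge\mu\one,\qquad x^\top\sigma\le20m\mu .
\]
Given a centered triple and $\zeta\in(0,1/2)$, the \textsc{recenter} problem asks for $x'>0$ and $y'$ such that $\sigma'=c-Ay'$ satisfies
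\[
\norm{A^\top x'-A^\top x}_\infty\le\zeta,\qquad x'\sigma'\ge\tfrac32\mu\one,\qquad x'^\top\sigma'\le15m\mu .
\]
\end{definition}

We will use the following solver. A weighted digraph is \emph{Eulerian} if each vertex has equal weighted in-degree and out-degree. Its Laplacian is the degree matrix minus the adjacency matrix.

\begin{theorem}[\cite{CKK+18}]\label{thm:lap}
Let $\mathcal L$ be the Laplacian of a strongly connected Eulerian digraph with $N$ edges, let $\mathcal U=(\mathcal L+\mathcal L^\top)/2$, and let $\delta\in(0,1/2)$. In time $\Ot(N)$ one can construct a linear operator $\mathcal Z$ such that, with high probability,
\[
\norm{\mathcal Zr-\mathcal L^\dagger r}_{\mathcal U}\le\delta\norm{\mathcal L^\dagger r}_{\mathcal U}\quad\text{for all } r\perp\one ,
\]
where $\norm r_{\mathcal U}^2=r^\top\mathcal Ur$. Both $\mathcal Z$ and $\mathcal Z^\top$ can be applied in time $\Ot(N\log(1/\delta))$.
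\end{theorem}

Here $\mathcal Z$ is a fixed number of Richardson iterations preconditioned by the sparse LU factorization of~\cite{CKK+18}. This is why it is linear and why its transpose is equally cheap to apply.

\subsubsection{Matrix Games}

In the next two problems, $J\in\R^{d\times d}$ is skew-symmetric, $d\ge2$, and $\gamma_2(J)\le1$. The matrix is given by a routine that computes $Jz$ in time $T\ge d$. We write $M(q)=\diag(q)J\diag(q)$.

\begin{definition}[\textsc{game}]
Given $\eps\in(0,1/2)$, find a probability vector $z$ with $Jz\le\eps\one$.
\end{definition}

\begin{definition}[\textsc{model}]
We are given a power of two $\Lambda$. Points $q_0,q_1,\dots$ of the Euclidean unit ball arrive one at a time, and may be chosen adaptively. After $q_t$ arrives, we must hold a representation of a matrix $\widetilde M$ with
\[
\norm{\widetilde M-M(q_t)}\le\frac1{4\Lambda},
\]
and answer queries $(\lambda,r)\mapsto(I-\lambda\widetilde M)^{-1}r$ for $\lambda\in[0,\Lambda]$. The \emph{weight} of an instance is the number of points and queries plus $\Lambda\big(1+\sum_t\norm{q_t-q_{t-1}}_2\big)$.
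\end{definition}

The inverse exists because $\norm{(I-S)r}_2\ge\norm r_2$ for every skew-symmetric $S$.

\section{Main results}\label{sec:results}

\begin{theorem}\label{thm:main}
There is a randomized algorithm for \textsc{mdp} that is always correct and has expected running time $\Ot(Nm^{2/3}\log^2(H/\eps))$.
\end{theorem}

\begin{theorem}\label{thm:game}
The \textsc{game} problem can be solved with high probability in time $\Ot(\eps^{-2/3}(T+1/\eps))$.
\end{theorem}

Since $m\le N$, Theorem~\ref{thm:main} limits any analogue for MDPs of the reduction in~\cite{DKZ22}.

\begin{corollary}
Suppose that solving polynomially bounded LPs with $S$ nonzeros to inverse-polynomial accuracy reduces, in time $\Ot(S^\beta)$, to one \textsc{mdp} instance with $H,1/\eps\le\poly(S)$. Then these LPs, and in particular 2-commodity flow on $S$ edges, can be solved to that accuracy in expected time $\Ot(S^{5\beta/3})$. This is subquadratic whenever $\beta<6/5$.
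\end{corollary}

\subsection{Overview of our proof}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Problem & Is solved by & Lemma\\\hline
\textsc{mdp} & $O(\log(mH/\eps))$ instances of \textsc{recenter} & \ref{lem:outer}\\\hline
\textsc{recenter} & one \textsc{game} with accuracy $\Theta(1/(m\log m))$ & \ref{lem:recenter}\\\hline
\textsc{game} & one \textsc{model} with $\Lambda=\Theta(\eps^{-1/3})$ and weight $\Ot(\eps^{-2/3})$ & \ref{lem:game}\\\hline
\textsc{model} & $\Ot(T+\Lambda^3)$ time per unit of weight & \ref{lem:model}\\\hline
\end{tabular}
\end{center}

\paragraph{From MDPs to games.}
After rescaling by the current point, the next point on the central path has $\ell_1$ norm $O(m)$. To make progress, it suffices to satisfy $O(m)$ linear inequalities up to a small constant error. If feasibility is expressed by a projection with bounded entries, this is a matrix game with accuracy about $1/m$. The orthogonal projection would require a Newton solve. We use instead the oblique projection given by the current policy, which requires only a directed Laplacian solve.

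\paragraph{The factorization norm.}
An entry of this projection is bounded by the probability that a time-reversed random walk reaches a certain state. Stopping the walk at $r$ random states changes the matrix by rank about $r$. The stopped walk sees only about a $1/r$ fraction of the rows, for any prescribed weighting of the rows. Hence the singular values decay like $1/r$ under every weighting, and their sum is $O(\log m)$.

\paragraph{Solving the game.}
We run multiplicative weights with implicit steps of size up to $\Lambda\approx\eps^{-1/3}$. A step at the distribution $z$ needs linear solves with a matrix close to $I-\lambda M(\sqrt z)$. There are $\Ot(\Lambda^2)$ steps, and $\sqrt z$ travels a total distance $\Ot(\Lambda)$. The bound on $\gamma_2$ makes $M$ Lipschitz in the nuclear norm. A move of length $k/\Lambda$ therefore needs a correction of rank only $\Ot(k)$. We store each correction as a short recipe that calls $J$, so applying it costs about as much as one product with $J$.

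\section{Proof details}\label{sec:details}

\subsection{MDP to RECENTER}

\begin{lemma}\label{lem:outer}
An \textsc{mdp} instance reduces to $K=O(\log(mH/\eps))$ instances of \textsc{recenter} with $\zeta=1/(3K)$, on an MDP with at most $2m$ actions, size $O(N)$ and horizon $H$. The additional time is $O(NK)$.
\end{lemma}

\begin{proof}
Give each state an extra \emph{quit} action with $p_a=0$ and cost $H+1$. The horizon bound remains valid. From now on $m$ includes these actions.

Set $x_a=1/(2m)$ on the original actions. They contribute a number in $[-1/2,1/2]$ to each entry of $A^\top x$. We can therefore give the quit actions values in $[1/2,3/2]$ so that $A^\top x=\one$. By the choice of $\zeta$, all entries of $A^\top x$ stay in $[1/2,2]$ during the first $K$ calls. By (F2), $\norm x_1\le2nH$ throughout.

The output of \textsc{recenter} is centered for both $\frac32\mu$ and $\frac34\mu$. So each call lets us raise or lower $\mu$ by a constant factor.

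We begin with the artificial costs $c^0=1/x$, for which $(x,0,1)$ is centered. We raise $\mu$ until $\mu\ge20nH(2m+H+1)$ and recenter once more. At this point
\[
\sigma_a\ge\frac{\mu}{2nH}\ge10\,|c_a-c^0_a|\quad\text{for all }a .
\]
Replacing $c^0$ by the true costs changes each slack by at most ten percent. The triple therefore remains centered.

We then lower $\mu$ until $40m^2\mu\le\eps/H$. Let $\pi$ choose at each state an action with the largest $x_a$. Since $x_s\ge(A^\top x)_s\ge1/2$, this action has $x_a\ge1/(2m)$. Hence $\sigma_a\le20m\mu/x_a\le\eps/H<1$. By (F1), $y\le v^*\le H\one$, so each quit action has slack at least $1$ and is not chosen. Applying (F1) again gives $v^\pi\le y+\eps\one$. Both stages use $O(\log(mH/\eps))$ calls.
\end{proof}

\subsection{RECENTER to GAME}

\subsubsection{The projection of a policy}

Fix $x>0$ with $b=A^\top x>0$. Let $X=\diag(x)$ and define
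\[
L=E^\top XA,\qquad \Pi=XAL^{-1}E^\top .
\]
The matrix $L$ has nonpositive off-diagonal entries, nonnegative row sums, and column sums $b>0$. So $L$ and all its principal submatrices are invertible. We have $\Pi XA=XA$, and thus $\Pi$ is a projection onto the range of $XA$.

For a set $C$ of states, let $\Gamma^C$ be the inverse of the principal submatrix of $L$ outside $C$, padded with zeros. Put $G^C=XA\Gamma^C$, so that $\Pi=G^\emptyset E^\top$. By the block inversion formula, $G^\emptyset-G^C$ has rank at most $|C|$.

We interpret $G^C$ through the \emph{reversed walk}. At state $t$, this walk \emph{uses} action $a$ with probability $x_ap_a(t)/x_t$ and then moves to $s(a)$. It stops with the remaining probability, which is $b_t/x_t>0$. Let $\phi^C_t(s)$ be the probability that the walk from $t$ visits $s$ and meets no state of $C$ strictly before its first visit to $s$.

\begin{lemma}\label{lem:walk}
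For every set $C$, all entries of $G^C$ lie in $[-1,1]$. Moreover, for all states $s$ and $t$,
\[
\sum_{a\in s}|G^C_{a,t}|\le2\phi^C_t(s).
\]
\end{lemma}

\begin{proof}
The columns $t\in C$ are zero, so let $t\notin C$. If $Q$ is the transition matrix of the reversed walk, then $L^\top=\diag(E^\top x)(I-Q)$. Kill the walk when it enters $C$. We count the action used to enter $C$, but no visit to $C$. Then $x_s\Gamma^C_{s,t}$ is the expected number of visits to $s$ by the walk from $t$. For $a\in s$, this gives
\begin{equation}\label{eq:walk}
G^C_{a,t}=x_a\Gamma^C_{s,t}-\sum_{j}x_ap_a(j)\Gamma^C_{j,t}
=\frac{x_a}{x_s}\,\E_t[\text{visits to }s]-\E_t[\text{uses of }a].
\end{equation}
For $t\ne s$, let $\phi(a)$ be the probability that the killed walk from $t$ first reaches $s$ by using $a$. Then $\sum_{a\in s}\phi(a)=\phi_t^C(s)$. If $s\in C$, then $G^C_{a,t}=-\phi(a)$ and both claims hold.

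Suppose now that $s\notin C$. Let $\beta_a$ be the probability that the killed walk from $s$ makes its first return to $s$ by using $a$. We claim that $\beta_a\le x_a/x_s$. Let $\nu_j$ be $x_s$ times the expected number of visits to $j$ before the first return, so that $\nu_s=x_s$. For every state $j$,
\[
\sum_ix_iQ_{ij}=\sum_{a\in j}x_a\norm{p_a}_1\le x_j .
\]
Counting only visits made in the first $k$ steps and inducting on $k$, we obtain $\nu_j\le x_j$ for all $j$. Therefore $x_s\beta_a=\sum_j\nu_jx_ap_a(j)/x_j\le x_a$, as claimed.

Let $\beta=\sum_{a\in s}\beta_a<1$. The walk from $s$ visits $s$ an expected $1/(1-\beta)$ times and uses $a$ an expected $\beta_a/(1-\beta)$ times. By \eqref{eq:walk},
\[
G^C_{a,s}=\frac{x_a/x_s-\beta_a}{1-\beta}.
\]
These numbers are nonnegative and sum to $1$ over $a\in s$, which settles the case $t=s$. For $t\ne s$, the Markov property gives $G^C_{a,t}=\phi^C_t(s)G^C_{a,s}-\phi(a)$. As $a$ ranges over $s$, this is a difference of two nonnegative vectors, each with sum $\phi^C_t(s)\le1$.
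\end{proof}

\begin{lemma}\label{lem:gamma}
All entries of $\Pi$ lie in $[-1,1]$, and $\gamma_2(\Pi)\le17+13\ln m$.
\end{lemma}

\begin{proof}
Each column of $\Pi$ is a column of $G^\emptyset$, so the first claim follows from Lemma~\ref{lem:walk}. Fix $f,q$ in the unit ball and let $B=\diag(f)\Pi\diag(q)$. Then $\norm B\le\norm B_F\le1$.

Fix an integer $r\ge1$. Obtain $\hat f$ from $f$ by zeroing the at most $r$ entries with $f_a^2>1/r$. Let $\psi_s=r\max_{a\in s}\hat f_a^2$. Then $\psi_s\le1$ and $\sum_s\psi_s\le r$. Form $C$ by including each state $s$ independently with probability $\psi_s$, and set
\[
B'=\diag(\hat f)\,G^CE^\top\diag(q).
\]
The rank of $B-B'$ is at most $r+|C|$.

Consider a reversed walk that is not killed at $C$, and hence is independent of $C$. If its distinct states, in order of first visit, are $s_1,s_2,\dots$, then
\[
\sum_j\psi_{s_j}\prod_{i<j}(1-\psi_{s_i})\le1,
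\]
because the left side is the probability that $C$ meets the walk. Averaging over walks from $t$ gives $\E_C\sum_s\psi_s\phi^C_t(s)\le1$. By Lemma~\ref{lem:walk}, for every $t$,
\[
\E_C\sum_a\hat f_a^2(G^C_{a,t})^2\le\E_C\sum_s\frac{\psi_s}r\cdot2\phi^C_t(s)\le\frac2r .
\]
Thus $\E\norm{B'}_F^2\le2/r$, while $\E|C|\le r$. By Markov's inequality, some $C$ has $|C|\le3r$ and $\norm{B'}_F^2\le6/r$.

It follows that the singular values of $B$ after the first $4r$ have squares summing to at most $6/r$. In particular, the $5r$-th is at most $\sqrt6/r$. This holds for every $r$, so
\[
\norm B_*\le4+5\sum_{r=1}^m\frac{\sqrt6}r\le17+13\ln m.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:apply}
Suppose $\frac12\one\le b\le2\cdot\one$, and let $\delta\in(0,1/2)$. In time $\Ot(N)$ we can construct, with high probability, a linear operator $Z$ such that $\widetilde\Pi=XAZE^\top$ satisfies $\norm{\widetilde\Pi-\Pi}\le\delta$. Products with $Z$, $\widetilde\Pi$ and $\widetilde\Pi^\top$ take time $\Ot(N\log(H/\delta))$.
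\end{lemma}

\begin{proof}
Form a digraph on the states and one extra root. For $s\ne t$, give the edge $s\to t$ weight $-L_{st}$. Give the edge from $s$ to the root the $s$-th row sum of $L$ as its weight. Give the edge from the root to $t$ weight $b_t$. This digraph is Eulerian and connected, hence strongly connected. It has $O(N)$ edges, and deleting the root from its Laplacian leaves $L$.

To approximate $L^{-1}r$, extend $r$ to a vector with sum zero, apply Theorem~\ref{thm:lap}, and subtract the root's entry from the result. This defines $Z$. It has the relative error of that theorem, in the norm given by $(L+L^\top)/2$. By diagonal dominance and (F2), the eigenvalues of this matrix lie in $[1/4,4nH]$. In particular $\norm{L^{-1}}\le4$. Also $\norm{XA},\norm E\le\poly(mH)$. So it suffices to run the solver with accuracy $\delta/\poly(mH)$.
\end{proof}

\subsubsection{The reduction}

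\begin{lemma}\label{lem:recenter}
With high probability, an instance of \textsc{recenter} with $m\ge2$ reduces to one \textsc{game} with $d=5m+2$, accuracy $\Theta(1/(m\log m))$, and $T=\Ot(N\log(H/\zeta))$. The additional time is $\Ot(T)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:apply} with $\delta=\zeta/(mH)^{C_1}$ for a large absolute constant $C_1$. We call a quantity \emph{negligible} if it is at most $\delta\poly(mH)$ in absolute value. Each such quantity below can be made smaller than $\zeta/100$ by the choice of $C_1$.

Let $o=x\sigma/\mu$, so that $o\ge\one$ and $\norm o_1\le20m$. For $\xi=(\xi^1,\xi^2)\in\R^{2m}$ define
\[
u=\one+(I-\widetilde\Pi^\top)(\xi^1-\one),\qquad v=o+\widetilde\Pi(\xi^2-o).
\]
Consider the $3m+1$ linear inequalities
\begin{equation}\label{eq:system}
u\ge0,\qquad v\ge0,\qquad u+v\ge6\cdot\one,\qquad \frac{o^\top u+\one^\top v-\one^\top o}m\le9 .
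\end{equation}
Write them as $K_0\xi+k_0\ge0$. The first $3m$ rows of $K_0$ are built from a constant number of copies of $I$, $\widetilde\Pi$ and $\widetilde\Pi^\top$. The last row has entries $O(1)$, since $\widetilde\Pi$ has entries $O(1)$ and $\norm o_1\le20m$. Hence $\gamma_2(K_0)=O(\log m)$ by Lemma~\ref{lem:gamma}. Similarly, $\norm{k_0}_\infty=O(m)$.

\emph{The system has a short approximate solution.} By (F3), there is a feasible pair $(\hat x,\hat y)$ for $b=A^\top x$ with $\hat x\hat\sigma=9\mu\one$. Let $\hat u=\hat x/x$ and $\hat v=x\hat\sigma/\mu$. Then $\hat u\hat v=9\cdot\one$, and so $\hat u+\hat v\ge6\cdot\one$. Feasibility says that $\hat v-o$ lies in the range of $XA$ and that $\hat u-\one$ is orthogonal to this range. Thus
\[
\Pi(\hat v-o)=\hat v-o,\qquad \Pi^\top(\hat u-\one)=0,\qquad o^\top\hat u+\one^\top\hat v-\one^\top o=\hat u^\top\hat v=9m .
\]
It follows that $\hat\xi=(\hat u,\hat v)$ is nonnegative, has $\ell_1$ norm at most $R=29m$, and violates \eqref{eq:system} negligibly. In particular, $K_0\hat\xi+k_0\ge-\frac1{100}\one$.

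\emph{The game.} Append a zero column to $K_0$ and define
\[
K=[K_0\ \ 0]+\frac1R\Big(k_0+\frac1{50}\one\Big)\one^\top,\qquad
J_0=\begin{pmatrix}0&-K\\K^\top&0\end{pmatrix}.
\]
The probability vector $q^*=(\hat\xi/R,\ 1-\norm{\hat\xi}_1/R)$ satisfies $Kq^*\ge\frac1{100R}\one$. We have $\gamma_2(J_0)=O(\log m)$ with a known constant, and products with $J_0$ take time $T$. After scaling $J_0$, one \textsc{game} gives a probability vector $(f,q)$ with
\[
-Kq\le\frac1{200R}\one,\qquad K^\top f\le\frac1{200R}\one .
\]
Then $\norm f_1/(100R)\le f^\top Kq^*\le1/(200R)$, so $\norm q_1\ge1/2$. Let $\xi$ be the first $2m$ entries of $Rq/\norm q_1$. It has $\norm\xi_1\le R$, and
\[
K_0\xi+k_0=\frac{RKq}{\norm q_1}-\frac1{50}\one\ge-\frac1{10}\one .
\]

\emph{Mapping the solution back.} Let $u,v$ correspond to this $\xi$. We return
\[
x'=\tfrac12\,x(\one+u),\qquad y'=y-\tfrac\mu2ZE^\top(\xi^2-o).
\]
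Then $x\sigma'/\mu=(o+v)/2$, and so $x'\sigma'/\mu=(\one+u)(o+v)/4$. In each coordinate, both factors are at least $0.9$ and their sum is at least $7.9$. Hence $x'>0$ and $x'_a\sigma'_a\ge\frac{0.9\cdot7}4\mu\ge\frac32\mu$.

Since $\Pi^2=\Pi$, the number
\[
e=(u-\one)^\top(v-o)=(\xi^1-\one)^\top(I-\widetilde\Pi)\widetilde\Pi(\xi^2-o)
\]
is negligible. Expanding gives
\[
\frac{x'^\top\sigma'}\mu=\frac{\one^\top o}2+\frac{o^\top u+\one^\top v-\one^\top o}2+\frac e4\le10m+4.55m+\frac e4\le15m .
\]
Finally, $\Pi XA=XA$ shows that $A^\top x'-A^\top x=\frac12A^\top X(\Pi-\widetilde\Pi)^\top(\xi^1-\one)$. Its entries are negligible.
\end{proof}

\subsection{GAME to MODEL}

Let $\Lambda$ be the power of two in $[\eps^{-1/3},2\eps^{-1/3})$. Set $\alpha=c_0/\Lambda$, where $c_0\le1/100$ is a small absolute constant. All entries of $J$ lie in $[-1,1]$. For $q,q'$ in the unit ball,
\[
M(q)-M(q')=\diag(q-q')J\diag(q)+\diag(q')J\diag(q-q').
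\]
The definition of $\gamma_2$ therefore gives
\begin{equation}\label{eq:lip}
\norm{M(q)}_*\le1,\qquad \norm{M(q)-M(q')}_*\le2\norm{q-q'}_2 .
\end{equation}

\subsubsection{One step}

Fix a positive probability vector $z$. An exact entropic proximal step of size $\lambda$ would solve $w=z\exp(\lambda Jw)$. We linearize this equation on coordinates that move little, and use an explicit step on the others.

For $\lambda\in[0,\Lambda]$ let
\[
g=\lambda Jz,\qquad \chi_i=\min\{1,\max\{0,\,2-10|g_i|\}\}.
\]
Thus $\chi_i=1$ when $|g_i|\le0.1$, and $\chi_i=0$ when $|g_i|\ge0.2$. Define $w$ and $\ell$ by the linear equations
\begin{equation}\label{eq:step}
w=z\big((\one-\chi)e^g+\chi(\one+\ell)\big),\qquad \ell=\lambda Jw .
\end{equation}
To solve them, put $h=w-z$, $D=\diag(z\chi)$ and $r=z\big((\one-\chi)(e^g-\one)+\chi g\big)$. The equations become $(I-\lambda DJ)h=r$. They have a unique solution, since
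\begin{equation}\label{eq:inverse}
(I-\lambda DJ)^{-1}=I+\lambda D^{1/2}\big(I-\lambda M(\sqrt{z\chi})\big)^{-1}D^{1/2}J .
\end{equation}
The inner inverse has spectral norm at most $1$. We also have $\norm{D^{1/2}Jf}_2\le\norm f_1$ and $\norm{D^{1/2}f}_1\le\norm f_2$ for all $f$. Hence the matrix in \eqref{eq:inverse} has $\ell_1\to\ell_1$ norm at most $1+\Lambda$.

We measure the step by $\norm h_1$ and by the mass of the coordinates treated explicitly,
\[
\rho=\sum_i(1-\chi_i)z_i\max\{1,e^{g_i}\}.
\]

\begin{lemma}\label{lem:progress}
Suppose $\rho\le\alpha^2$ and $\norm h_1\le\alpha$. Then $w\ge0$, and $\Delta=1-\norm{ze^\ell}_1$ satisfies
\[
\Delta\ge\tfrac12\norm{\sqrt{ze^\ell}-\sqrt z}_2^2,\qquad \Delta=\Omega\big(\rho+\norm h_1^2\big).
\]
\end{lemma}

\begin{proof}
We have $\norm{\ell-g}_\infty\le\lambda\norm h_1\le c_0$. So $\chi_i>0$ implies $|\ell_i|\le0.21$, and $\chi_i<1$ implies $|\ell_i|\ge0.09$. The first implication gives $w\ge0$.

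Let $\kappa(t)=1-e^t+te^t=\int_0^tse^s\,ds$. This function has three properties.
\begin{enumerate}
\item[(a)] For all $t$, $\kappa(t)\ge(e^{t/2}-1)^2$. This follows from $t/2\ge1-e^{-t/2}$.
\item[(b)] For $|t|\le0.21$, we have $\kappa(t)\ge0.4t^2$ and $|t(1+t-e^t)|\le0.14t^2\le\kappa(t)/2$, by Taylor's theorem.
\item[(c)] For $|t|\ge0.09$, we have $1+(1+|t|)e^t\le C_0\kappa(t)$ for an absolute constant $C_0$. Indeed, the ratio is continuous there and has finite limits at $\pm\infty$.
\end{enumerate}
Choose $c_0\le1/(4C_0)$. If $\chi_i<1$, then (c) gives
\[
|\ell_i(e^{g_i}-e^{\ell_i})|\le2c_0|\ell_i|e^{\ell_i}\le\kappa(\ell_i)/2 .
\]
Together with (b) and \eqref{eq:step}, this shows $|\ell_i(w_i-z_ie^{\ell_i})|\le z_i\kappa(\ell_i)/2$ for every $i$.

Let $\mathcal K=\sum_iz_i\kappa(\ell_i)$. Skew-symmetry gives $w^\top\ell=0$, and hence
\[
\Delta=\sum_i\big(z_i-z_ie^{\ell_i}+w_i\ell_i\big)=\mathcal K+\sum_i\ell_i(w_i-z_ie^{\ell_i})\ge\mathcal K/2 .
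\]
The first bound now follows from (a). For the second, (c) gives $\rho\le2C_0\mathcal K$. By (b) and Cauchy--Schwarz,
\[
\norm h_1\le\rho+\sum_iz_i\chi_i|\ell_i|\le\rho+\sqrt{2.5\,\mathcal K}.
\]
Since $\rho\le1$, we conclude that $\rho+\norm h_1^2=O(\mathcal K)$.
\end{proof}

\begin{lemma}\label{lem:search}
Suppose the current point of a \textsc{model} instance is $\sqrt z$, and let $\eta\in(0,\alpha/8]$. Using $O(\log^2(\Lambda/\eta))$ queries and $O(T\log^2(\Lambda/\eta))$ further time, we can find $\lambda\in[0,\Lambda]$ and $\tilde w\ge0$ such that:
\begin{enumerate}
\item the hypotheses of Lemma~\ref{lem:progress} hold at $\lambda$;
\item either $\lambda=\Lambda$ or $\Delta=\Omega(\Lambda^{-2})$;
\item $\norm{\tilde w-w}_1\le\eta/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Testing one value.} Given $\lambda$, compute $\rho$ and reject if $\rho>\alpha^2/4$. Otherwise $\norm{\sqrt{z\chi}-\sqrt z}_2^2\le\rho\le\alpha^2/4$, and \eqref{eq:lip} gives
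\[
\lambda\norm{\widetilde M-M(\sqrt{z\chi})}\le\tfrac14+c_0\le0.3 .
\]
So $\norm{(I-\lambda\widetilde M)^{-1}}\le1/0.7$. Richardson iteration for $I-\lambda M(\sqrt{z\chi})$, preconditioned by $I-\lambda\widetilde M$, then contracts the Euclidean error by a factor $3/7$ per query. Since $\norm r_1\le1$, formula \eqref{eq:inverse} yields $\tilde h$ with $\norm{\tilde h-h}_1\le\eta/\Lambda$ after $O(\log(\Lambda/\eta))$ queries.

We accept $\lambda$ if $\norm{\tilde h}_1\le\alpha/2$, and reject it otherwise. An accepted value satisfies the first item. Since $w\ge0$, the vector $\tilde w=\max\{z+\tilde h,0\}$ satisfies the third. A rejected value has $\rho>\alpha^2/4$ or $\norm h_1>3\alpha/8$. The value $0$ is accepted.

\emph{Continuity.} Start at an accepted value and change it by $\tau\le1$ within $[0,\Lambda]$. Each $g_i$ changes by at most $\tau$, and each $\chi_i$ by at most $10\tau$. At the accepted value, $\sum_iz_i\max\{1,e^{g_i}\}\le e^{0.2}+\rho\le2$. So $\rho$ changes by $O(\tau)$, and $r$ changes by $O(\tau)$ in $\ell_1$. The matrix $\lambda DJ$ changes by $O(\Lambda\tau)$ in the $\ell_1\to\ell_1$ norm. By the norm bound after \eqref{eq:inverse}, $h$ changes by $O(\Lambda^3\tau)$ in $\ell_1$.

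\emph{Bisection.} If $\Lambda$ is accepted, return it. Otherwise bisect between an accepted and a rejected value until they differ by at most a sufficiently small constant times $\Lambda^{-4}$. This takes $O(\log(2\Lambda))$ tests. By continuity, the accepted value has $\rho\ge\alpha^2/8$ or $\norm h_1\ge\alpha/4$. Lemma~\ref{lem:progress} then gives $\Delta=\Omega(\Lambda^{-2})$.
\end{proof}

\subsubsection{The reduction}

\begin{lemma}\label{lem:game}
An instance of \textsc{game} reduces to one instance of \textsc{model} with $\Lambda=\Theta(\eps^{-1/3})$ and weight $\Ot(\eps^{-2/3})$. The additional time is $\Ot(\eps^{-2/3}T)$.
\end{lemma}

\begin{proof}
We maintain a vector $\bar w\ge0$, initially zero, together with
\[
\Phi=\ln\norm{e^{J\bar w}}_1,\qquad z=e^{J\bar w}/\norm{e^{J\bar w}}_1 .
\]
Initially $\Phi=\ln d$. We always have $\Phi\ge0$, because $\bar w^\top J\bar w=0$ forces some entry of $J\bar w$ to be nonnegative.

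Let $S=\lceil C_2\Lambda^2\ln d\rceil$ for a large constant $C_2$, and let $\eta=1/S$. In each step we send the point $\sqrt z$ to the model, apply Lemma~\ref{lem:search}, and add $\lambda\tilde w$ to $\bar w$. We stop once $\norm{\bar w}_1\ge(1+\ln d)/\eps$.

Since $\norm{\lambda J\tilde w-\ell}_\infty\le\eta$, a step changes $\Phi$ by at most $\ln(1-\Delta)+\eta\le-\Delta+\eta$. During the first $S$ steps we therefore have
\begin{equation}\label{eq:potential}
\Phi\le1+\ln d,\qquad \sum\Delta\le1+\ln d .
\end{equation}
So only $O(\Lambda^2\ln d)$ of these steps have $\lambda<\Lambda$. Each step with $\lambda=\Lambda$ increases $\norm{\bar w}_1$ by at least $\Lambda(1-\alpha)-\eta\ge\Lambda/2$. There are thus $O(\ln d/(\eps\Lambda))=O(\Lambda^2\ln d)$ such steps. The constants in both counts are independent of $C_2$, so for large $C_2$ the algorithm stops within $S$ steps.

At that point $J\bar w\le\Phi\one\le(1+\ln d)\one$. Hence $\bar w/\norm{\bar w}_1$ solves the game.

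It remains to bound the weight. There are $\Ot(S)$ points and queries. Normalizing a vector at most doubles its distance to a given unit vector. By Lemma~\ref{lem:progress}, a step therefore moves $\sqrt z$ by at most $2\sqrt{2\Delta}+O(\eta)$. By \eqref{eq:potential} and Cauchy--Schwarz, the total distance is $O(\sqrt{S\ln d})=O(\Lambda\ln d)$. The weight is $\Ot(\Lambda^2)$.
\end{proof}

\subsection{Solving MODEL}

\subsubsection{An implicit low-rank approximation}

\begin{lemma}\label{lem:sketch}
Let $B\in\R^{d\times d}$, and suppose products with $B$ and $B^\top$ take time $O(T)$. Suppose $\norm B_*\le k\theta$, where $k\ge1$ and $\theta>0$. In time $\Ot(kT+k^3)$ we can construct representations of matrices $U,V$ with $\Ot(k)$ columns such that, with high probability,
\[
\norm{B-UV^\top}\le2\theta .
\]
Products with $U$, $V$ and their transposes take time $\Ot(T+k^2)$.
\end{lemma}

\begin{proof}
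Pad $d$ to a power of two. The matrix $Y=B(B^\top B+\theta^2I)^{-1/2}$ has $\norm Y\le1$. Since $t^2/(t^2+\theta^2)\le t/\theta$ for $t\ge0$, it also has $\norm Y_F^2\le k$.

Let $\Psi$ be a subsampled randomized Hadamard transform~\cite{Tro11}. It applies random signs and an orthogonal Hadamard transform, samples $k'$ coordinates uniformly with replacement, and scales by $\sqrt{d/k'}$. Products with $\Psi$ and $\Psi^\top$ take time $\Ot(d+k')$.

By Hoeffding's inequality for vectors, all rows of $Y$ have squared norm $\Ot(k/d)$ after the signs and the transform, with high probability. Given this event, $Y^\top\Psi^\top\Psi Y$ is an average of $k'$ independent positive semidefinite matrices. Each has norm $\Ot(k)$ and mean $Y^\top Y\preceq I$. By the matrix Bernstein inequality~\cite{Tro12}, some $k'=\Ot(k)$ gives
\[
\norm{Y^\top\Psi^\top\Psi Y-Y^\top Y}\le\tfrac12
\]
with high probability.

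Define
\[
V=B^\top\Psi^\top,\qquad U=BV(V^\top V+\theta^2I)^{-1}.
\]
The preceding bound implies $B^\top B\preceq VV^\top+\frac12(B^\top B+\theta^2I)$. Hence $B^\top B\preceq2(VV^\top+\theta^2I)$, and
\[
\norm{B-UV^\top}=\theta^2\norm{B(VV^\top+\theta^2I)^{-1}}\le\theta\,\norm{B(VV^\top+\theta^2I)^{-1/2}}\le\sqrt2\,\theta .
\]
We store only $\Psi$, the routine for $B$, and the $k'\times k'$ matrix $(V^\top V+\theta^2I)^{-1}$. Forming $V^\top V=\Psi BB^\top\Psi^\top$ column by column takes time $\Ot(k(T+k))$, and the inversion takes time $\Ot(k^3)$. The formulas for $U$ and $V$ give the stated product time.
\end{proof}

\subsubsection{Maintaining the approximation}

\begin{lemma}\label{lem:model}
An instance of \textsc{model} of weight $W\le\poly(d/\eps)$ can be solved with high probability in time $\Ot(W(T+\Lambda^3))$.
\end{lemma}

\begin{proof}
Insert points on the segments between consecutive input points, so that all consecutive distances are at most $1/\Lambda$. There are still at most $W$ points. We rename them $q_0,q_1,\dots$.

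If $\Lambda$ divides $t$, let $k_t=\Lambda$ and $B_t=M(q_t)$. Otherwise, let $k_t$ be the largest power of two dividing $t$, and let $B_t=M(q_t)-M(q_{t-k_t})$. In both cases \eqref{eq:lip} gives $\norm{B_t}_*\le2k_t/\Lambda$, and products with $B_t=-B_t^\top$ take time $O(T)$.

The \emph{chain} of $t$ starts at $t$ and repeatedly replaces an index $j$ by $j-k_j$, ending at a multiple of $\Lambda$. It has at most $\ell_0=1+\log_2\Lambda$ indices. Their values $k_j$ sum to at most $2\Lambda$, and their matrices $B_j$ sum to $M(q_t)$. Apart from $t$ itself, the chain of $t$ is contained in the chain of $t-1$.

When $q_t$ arrives, apply Lemma~\ref{lem:sketch} to $B_t$ with $\theta=1/(8\Lambda\ell_0)$ and $k=16k_t\ell_0$. This gives factors $U_t,V_t$. The randomness is drawn after $B_t$ is fixed, so a union bound covers adaptively chosen points. Let $U$ and $V$ concatenate the factors along the chain, and put $\widetilde M=UV^\top$. Then
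\[
\norm{\widetilde M-M(q_t)}\le2\theta\ell_0=\frac1{4\Lambda}.
\]
Both $U$ and $V$ have $\Ot(\Lambda)$ columns, and products with them or their transposes take time $\Ot(T+\Lambda^2)$.

We maintain the small matrix $V^\top U$ explicitly. Its only new entries at time $t$ are those of $V^\top U_t$ and $U^\top V_t$. Computing these column by column takes time $\Ot(k_t(T+\Lambda^2))$, which also covers the call to Lemma~\ref{lem:sketch}. Each power of two $2^i\le\Lambda$ occurs as $k_t$ for at most $W/2^i$ indices $t\ge1$. Hence $\sum_tk_t\le\Lambda+\ell_0W=\Ot(W)$, and all updates together take time $\Ot(W(T+\Lambda^2))$.

A query is answered by the Woodbury identity,
\[
(I-\lambda UV^\top)^{-1}r=r+\lambda U(I-\lambda V^\top U)^{-1}V^\top r .
\]
Using Gaussian elimination on the small matrix, this takes time $\Ot(T+\Lambda^3)$.
\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
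Apply Lemma~\ref{lem:game} and then Lemma~\ref{lem:model}, with $W=\Ot(\eps^{-2/3})$ and $\Lambda^3=O(1/\eps)$.
\end{proof}

\begin{theorem}[Restatement of Theorem~\ref{thm:main}]
Given an MDP with $m$ actions, size $N$ and horizon $H$, and given $\eps\in(0,1/2)$, we can compute a vector $y$ and a deterministic policy $\pi$ with $y\le v^*\le v^\pi\le y+\eps\one$ in expected time $\Ot(Nm^{2/3}\log^2(H/\eps))$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:outer}, it suffices to solve $K=O(\log(mH/\eps))$ instances of \textsc{recenter} with $\zeta=1/(3K)$. By Lemma~\ref{lem:recenter}, each reduces to a game of dimension $O(m)$, accuracy $\Theta(1/(m\log m))$, and product time $T=\Ot(N\log(H/\eps))$. Since $m\le N$, Theorem~\ref{thm:game} solves this game in time
\[
\Ot\big(m^{2/3}(T+m)\big)=\Ot\big(Nm^{2/3}\log(H/\eps)\big).
\]

An attempt at \textsc{recenter} thus succeeds within this time with probability at least $1/2$. Its output conditions can be checked in time $O(N)$. If an attempt exceeds the time bound, meets an undefined operation or fails the check, we repeat it with fresh randomness. Each instance needs at most two attempts in expectation, and every accepted output is valid. Summing over the $K$ instances gives the stated bound.
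\end{proof}

\end{document}
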